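\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Exceptional sets for quasiregular local homeomorphisms]{Exceptional sets in the theorems of Makarov and Fatou for quasiregular local homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sets on which the Law of the Iterated Logarithm and Fatou's theorem can fail for locally injective quasiregular mappings of a half-space of dimension at least three. They are exactly the sets of less than full dimension with respect to some doubling measure. In particular, a Bloch mapping can have maximal growth, and a bounded mapping can fail to have a limit, along every vertical ray outside a set of arbitrarily small Hausdorff dimension.
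\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, $n=d+1$ and $\R^n_+=\{(x,y):x\in\R^d,\ y>0\}$. A locally Lipschitz function or mapping $F$ on $\R^n_+$ is called \textit{Bloch} if $y\|DF(x,y)\|$ is essentially bounded. Integration gives $|F(x,y)|=O(\log(1/y))$ as $y\to0$. For harmonic functions, both this bound and plain boundedness improve at almost every boundary point.

\begin{thmx}[Fatou, Makarov \cite{M}]\label{classical}
Let $u$ be harmonic in $\R^n_+$. If $u$ is bounded, it has a nontangential limit at almost every $x\in\R^d$. If $u$ is Bloch, then for almost every $x\in\R^d$,
\begin{equation}\label{lil}
\limsup_{y\to0}\frac{|u(x,y)|}{\sqrt{\log(1/y)\log\log\log(1/y)}}<\infty .
\end{equation}
\end{thmx}

Llorente and Nicolau \cite{LN} asked how far harmonicity can be weakened in the Law of the Iterated Logarithm (LIL) \eqref{lil}, and extended it to smooth functions with suitable control on $\nabla\Delta u$. Here we study the question for the spatial counterparts of analytic functions, for which no information on the laplacian is available. A continuous mapping $f\in W^{1,n}_{\rm loc}(\R^n_+,\R^n)$ is \textit{$K$-quasiregular} if $\|Df\|^n\le K\det Df$ almost everywhere.

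In the plane, Sto\"{\i}low factorization shows that Fatou's theorem holds for quasiregular mappings once length is replaced by a doubling measure depending on the mapping. There is no such factorization in space, and the validity of Fatou's theorem there is an old problem; see \cite{Ra} and \cite[Section 18]{PW}. It motivated Wolff's work on the $p$-laplacian \cite{W}. Martio and Rickman \cite{MR} proved that a bounded quasiregular mapping of the unit ball has radial limits almost everywhere if its multiplicity in $B(0,r)$ is $O((1-r)^{-a})$ with $a<d$. Rajala \cite{Ra} proved that a locally injective one has radial limits at infinitely many points. In the other direction, Martio and Srebro \cite{MS} found bounded locally injective examples with no radial limit on a set of dimension less than, but arbitrarily close to, $d$. Examples with branching are given in \cite{HR,PW}.

Our aim is to describe the exceptional sets completely for locally injective mappings. A Borel measure $\mu$ on $\R^d$ is \textit{doubling} if $0<\mu(2B)\le C\mu(B)<\infty$ for all balls $B$. Call $E\subset\R^d$ \textit{thin} if there are a doubling measure $\mu$, an exponent $0<s<1$ and balls $\Delta_i$ with
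\begin{equation}\label{thin}
\sum_i\mu(\Delta_i)^s<\infty ,
\end{equation}
such that every point of $E$ lies in balls $\Delta_i$ of arbitrarily small radius. When $\mu$ is Lebesgue measure, this means that $E$ has Hausdorff dimension less than $d$. The main result is the following.

\begin{theorem}\label{main}
For a set $E\subset\R^d$, $d\ge2$, the following are equivalent.
\begin{enumerate}
\item[a)] $E$ is thin.
\item[b)] There is a locally injective quasiregular Bloch mapping $F$ on $\R^n_+$ such that
$$\limsup_{y\to0}\frac{|F(x,y)|}{\log(1/y)}>0\qquad\text{for every }x\in E .$$
\item[c)] There is a bounded locally injective quasiregular mapping on $\R^n_+$ which has no vertical limit at any point of $E$.
\item[d)] There is a locally injective quasiregular mapping on $\R^n_+$ which has no finite vertical limit at any point of $E$.
\end{enumerate}
\end{theorem}

Failure of \eqref{lil} on $E$ for a Bloch mapping in this class lies between b) and d). So the thin sets are also exactly the exceptional sets for the LIL. The two halves of Theorem \ref{main} come from more precise statements. The first needs no growth assumption.

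\begin{theorem}\label{positive}
A locally injective $K$-quasiregular mapping $f:\R^n_+\to\R^n$ has a finite nontangential limit at every point outside a thin set. In \eqref{thin} one can take $s=1/2$ and a measure whose doubling constant depends only on $d$ and $K$.
\end{theorem}

\begin{theorem}\label{negative}
Let $\mu$ be doubling, let $0<s<1$, and let $\Delta_i$ be balls of radii $r_i$ satisfying \eqref{thin}. There are a locally injective quasiregular mapping $f=(f_1,\dots,f_n):\R^n_+\to\R^n_+$ and constants $c,C>0$ such that $y\|Df\|\le Cf_n$ almost everywhere and, for every $x\in\R^d$,
$$f_n(x,r_i)\ge c/r_i$$
whenever $x\in\Delta_i$ and $r_i$ is small enough, depending on $x$.
\end{theorem}

The mapping in Theorem \ref{negative} is built by moving an immersed hypersurface outwards at finer and finer scales. As in Wolff's construction \cite{W}, each step adds a rapid periodic oscillation. The oscillation comes from an immersion of a punctured torus, as in Kirby's torus trick \cite{Ki}, and it makes the hypersurface flare out towards infinity except near the punctures. We then shrink the neighbourhoods of the punctures and move them to places where the balls $\Delta_i$ are sparse. Corrugations in the manner of Nash and Kuiper \cite{Ku} keep the distortion from accumulating. Theorem \ref{positive} rests on lifting maximal balls, a device that goes back to Zorich and to \cite{MRV}.

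Thin sets can have very small complements. This gives the following result.

\begin{cor}\label{small}
For every $\epsilon>0$ there are a set $X\subset\R^d$ with $\dim X\le\epsilon$ and locally injective quasiregular mappings $F,g,h$ on $\R^n_+$ such that, for every $x\notin X$:
\begin{enumerate}
\item[a)] $F$ is Bloch and $\liminf_{y\to0}|F(x,y)|/\log(1/y)\ge1$;
\item[b)] $g$ is bounded and $g(x,y)$ has no limit as $y\to0$;
\item[c)] $h$ is bounded and $h(x,y)\to0$ as $y\to0$.
\end{enumerate}
On the other hand, the set where a locally injective $K$-quasiregular mapping has finite nontangential limits meets every ball in a set of dimension at least $\alpha(d,K)>0$.
\end{cor}

Thus the theorems of Makarov and Fatou, and the uniqueness theorem of F. and M. Riesz, can all fail outside a set of arbitrarily small dimension. In particular, the dimension of the set of radial limits of a bounded quasiregular mapping has no positive lower bound independent of $K$. At the same time, being null for every doubling measure does not make a set exceptional.

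\begin{cor}\label{null}
There is a compact set in $\R^d$, null for every doubling measure, which contains a point of finite nontangential limit of every locally injective quasiregular mapping on $\R^n_+$.
\end{cor}

Two comments are in order.

1. The mapping $g$ has no limit along any nontangential curve ending outside $X$, so Corollary \ref{small} transfers to the unit ball. There the multiplicity of $g$ in $B(0,r)$ is $O((1-r)^{-d})$, by Theorem \ref{qr} a) below. Hence the theorem of Martio and Rickman fails at the endpoint $a=d$, a case raised in \cite{LV}.

2. Local injectivity is used in an essential way in the proof of Theorem \ref{positive}. We do not characterize the exceptional sets of mappings with branching.

Section 2 collects auxiliary facts, and Section 3 contains the basic step of the construction. The three theorems are proved in Section 4 and the corollaries in Section 5.

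\section{Preliminary results}

If $\mu$ is doubling, there are $0<\alpha\le\beta$ and $C$, depending only on $d$ and the doubling constant, such that
\begin{equation}\label{doub}
C^{-1}(r/R)^\beta\le\frac{\mu(B(x,r))}{\mu(B(x,R))}\le C(r/R)^\alpha ,\qquad 0<r\le R .
\end{equation}

Fix an integer $L\ge3$ and let $Q_k(x)$ be the half-open $L$-adic cube of side $L^{-k}$ containing $x$. A \textit{selection} assigns to each $L$-adic cube $Q$ of side at most $1$ a child $Q^*$ whose closure misses $\partial Q$. Put
$$N_k(x)=\#\{0\le j<k:\ Q_{j+1}(x)\ne Q_j(x)^*\}.$$
The first lemma uses a classical construction of singular doubling measures; compare \cite{Wu}.

\begin{lem}\label{select}
Given a selection and $\gamma>0$, there are a measure $\mu$, with doubling constant depending only on $d,L,\gamma$, and balls $\Delta_i$ with $\sum\mu(\Delta_i)^{1/2}<\infty$ such that the following holds. For every $x$ and every sufficiently large $k$ with $N_k(x)\ge\gamma k$, the point $x$ lies in a ball $\Delta_i$ of radius $\sqrt d\,L^{-k}$.
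\end{lem}

\begin{proof}
Choose $0<\eta\le L^{-d}/2$ with $L^d\eta^{\gamma/2}\le1/2$. Give mass $1$ to each unit cube. Inductively, give mass $\eta\mu(Q)$ to each child of $Q$ other than $Q^*$, and the rest to $Q^*$. If two cubes of equal size touch and have different parents, neither is selected, so the ratio of their masses equals that of their parents. If they have the same parent, the ratio is at most $1/\eta$. So touching cubes of equal size always have mass ratio at most $1/\eta$. The same bound holds for a parent and its child. Hence $\mu$ is doubling.

A cube of side $L^{-k}$ on which $N_k\ge\gamma k$ has mass at most $\eta^{\gamma k}$. The sum of $\mu(Q)^{1/2}$ over such cubes inside a unit cube $Q_0$ is therefore at most $2^{-k}$. Keep those with $k\ge k(Q_0)$, where $\sum_{Q_0}2^{-k(Q_0)}<\infty$, and replace each by the concentric ball of radius $\sqrt d\,L^{-k}$.
\end{proof}

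\begin{lem}\label{cover}
For every $N\ge1$ there is $0<\sigma<1/8$ with the following property. Suppose $P\subset\R^d$ has at most $N$ points in each ball of radius $1$. Then the points within distance $\sigma$ of $P$, or within distance $1/8$ of $\Z^d$, can be covered by closed balls $B(c_j,r_j)$ such that $\sigma\le r_j\le1/4$ and the balls $B(c_j,r_j+\sigma)$ are pairwise disjoint.
\end{lem}

\begin{proof}
Join two points of $P$ if their distance is less than $1/(2N)$. The components of this graph have at most $N$ points. In each component start with the balls $B(p,\sigma)$. As long as the doubles of two balls meet, delete the smaller ball and multiply the radius of the larger by $5$. The final balls cover the initial ones and have radii at most $5^N\sigma$. If $\sigma$ is small, all their doubles are disjoint.

Given $k\in\Z^d$, at most $N$ of these doubles meet $B(k,1/2)$. So, if $\sigma$ is small, there is $r\in[1/8,1/4]$ such that the shell $\{r\le|\xi-k|\le r+\sigma\}$ meets none of them. Add the ball $B(k,r)$ to the family and delete the balls it contains.
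\end{proof}

The periodic model for our construction comes from immersion theory.

\begin{thmx}[\cite{Ph}]\label{phillips}
Let $M$ and $M'$ be smooth manifolds of equal dimension without boundary, with $M$ connected and noncompact. Taking differentials induces a bijection between regular homotopy classes of immersions $M\to M'$ and homotopy classes of bundle maps $TM\to TM'$ which are isomorphisms on the fibres.
\end{thmx}

\begin{lem}\label{model}
Let $\Omega=\{\xi\in\R^d:\dist(\xi,\Z^d)\ge1/10\}$. There are $t_0>2$ and smooth maps $W:\Omega\to\R^d$ and $U:\Omega\times[0,\infty)\to\R^d$, both $\Z^d$-periodic in $\xi$, such that
$$U=0\ \text{ for }t\le2,\qquad U=tW\ \text{ for }t\ge t_0,$$
and $\det DW>0$, $\det(I+D_\xi U)>0$.
\end{lem}

\begin{proof}
Let $\T^d=\R^d/\Z^d$. By Theorem \ref{phillips} there is an immersion $W:\T^d\setminus\{0\}\to\R^d$ such that $DW$ is homotopic to the constant $I$ among maps into $GL_d^+$. Let $M=\{\xi\in\T^d:\dist(\xi,0)>1/20\}$ and fix $t_1>3$ with $t_1>\sup_M\|(DW)^{-1}\|$. Then $sI+tDW$ is invertible on $M$ for $0\le s\le1$ and $t\ge t_1$.

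It follows that $\xi\mapsto\xi+t_1W(\xi)$ is an immersion $M\to\T^d$. It is homotopic to the inclusion, and its differential is homotopic to $I$. By Theorem \ref{phillips} it is regularly homotopic to the inclusion. Lift the regular homotopy to the form $\xi+U(\xi,t)$, $3\le t\le t_1$, with $U(\cdot,3)=0$. Then $U(\cdot,t_1)-t_1W$ is a constant, which we remove by a time-dependent translation. Put $U=0$ for $t\le3$ and $U=tW$ for $t\ge t_1$. Finally, mollify in $t$ with a narrow even kernel. This preserves $\det(I+D_\xi U)>0$ on $\Omega$, because $\Omega/\Z^d$ is compact.
\end{proof}

We also use three standard facts. A map $f$ is \textit{quasisymmetric with control} $\varphi$, where $\varphi$ is a homeomorphism of $[0,\infty)$, if it is injective and $|a-b|\le t|a-c|$ implies $|f(a)-f(b)|\le\varphi(t)|f(a)-f(c)|$.

\begin{thmx}\label{qr}
Let $n\ge3$ and $K\ge1$.
\begin{enumerate}
\item[a)] There is $\psi=\psi(n,K)\in(0,1)$ such that every locally injective $K$-quasiregular mapping on a ball $B$ is injective on $\psi B$ \cite{MRV}, \cite[III.3.4]{Ri}.
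\item[b)] An injective $K$-quasiregular mapping on a ball $B$ is quasisymmetric on $\frac12B$, with control depending only on $n$ and $K$ \cite[Theorem 11.14]{H}. Its inverse is $K^{n-1}$-quasiregular.
\item[c)] Locally uniform limits of $K$-quasiregular mappings are $K$-quasiregular \cite[VI.8.6]{Ri}.
\end{enumerate}
\end{thmx}

\section{Moving hypersurfaces}

In this section $c$ and $C$ denote positive constants depending only on $d$, and $e=(0,\dots,0,1)\in\R^n$. For a smooth immersion $z:\R^d\to\R^n$ put $\lambda_z=\|Dz\|$, and let $\bn$ be the unit normal with $\det(Dz,\bn)>0$. We write $z\in\cS(\kappa,\ell)$ if, at every point and for all $v\in\R^d$,
$$|Dz\,v|\ge\kappa^{-1}\lambda_z|v|,\qquad \ell\|D^2z\|\le\lambda_z,\qquad z\cdot e\ge\ell\lambda_z .$$
The class grows when $\kappa$ increases or $\ell$ decreases. Also, $z\in\cS(\kappa,\ell)$ if and only if $z(\ell\,\cdot)\in\cS(\kappa,1)$.

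If $z\in\cS(\kappa,1)$, then $\log\lambda_z$ is $1$-Lipschitz. So if $\Phi$ is locally Lipschitz with $\|D\Phi\|\le M\lambda_z$, its standard mollification $\widetilde\Phi$ at a scale $\eps\le1$ satisfies
\begin{equation}\label{moll}
|\widetilde\Phi-\Phi|\le CM\eps\lambda_z,\qquad\|D\widetilde\Phi\|\le CM\lambda_z,\qquad\|D^2\widetilde\Phi\|\le CM\lambda_z/\eps .
\end{equation}

An \textit{$H$-sweep} from $z$ to $z'$ is a continuous map $Z:\R^d\times[0,1]\to\R^n$ with $Z(\cdot,0)=z$ and $Z(\cdot,1)=z'$, smooth on each of finitely many closed slabs $\R^d\times[t_i,t_{i+1}]$ covering its domain, such that at every $(x,t)$
\begin{equation}\label{sweep}
\|DZ\|\le H\lambda_z(x),\qquad\det DZ\ge\lambda_z(x)^n/H,\qquad Z\cdot e\ge\lambda_z(x)/H .
\end{equation}
These inequalities make $\lambda_{z'}$ comparable to $\lambda_z$. Hence sweeps can be concatenated, and the variable $x$ can be dilated, at the cost of changing $H$ by an amount that does not depend on $z$.

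We first show that distortion can be removed at a polynomial cost in scale. Put $\kappa_0=6^d$.

\begin{lem}\label{reset}
Let $\kappa\ge2$ and $z\in\cS(\kappa,1)$. There is an $H$-sweep, $H=H(d,\kappa)$, from $z$ to some $z'\in\cS(\kappa_0,\kappa^{-C})$ with $\lambda_{z'}\ge2^{-d}\lambda_z$.
\end{lem}

\begin{proof}
Write $\lambda=\lambda_z$ and fix $1\le i\le d$. We first construct a sweep to some $z'\in\cS(6\kappa,\kappa^{-C})$ with
\begin{equation}\label{onestep}
\lambda/2\le\lambda_{z'}\le3\lambda,\qquad|Dz'v|^2\ge\tfrac14\big(|Dz\,v|^2+\lambda^2v_i^2\big).
\end{equation}
Let $\bt$ be the unit tangent vector orthogonal to all $\partial_jz$, $j\ne i$, with $b=\partial_iz\cdot\bt>0$. Then $\lambda/\kappa\le b\le\lambda$ and
$$Dz\,v=\Pi v+bv_i\bt,$$
where $\Pi v$ lies in the span of the $\partial_jz$, $j\neq i$. The fields $\lambda\bt$ and $\lambda\bn$ have derivatives bounded by $\kappa^C\lambda$.

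Let $I$ be the union of the intervals of length $1/(16\kappa)$ centred at the points of $\frac12\Z$. Choose smooth $1$-periodic functions $\phi$ and $\varphi_2$ as follows:
\begin{itemize}
\item $0\le\phi\le1$, $\phi=1$ on $I$, and the mean $\bar\phi$ is at most $1/(4\kappa)$;
\item $1\le\varphi_2\le2$, $|\varphi_2'|\le1$, and $|\varphi_2'|=1$ outside $I$.
\end{itemize}
Let $\varphi_1(t)=\int_0^t(\phi-\bar\phi)$, so that $|\varphi_1|\le1/(4\kappa)$. We may assume $|\varphi_1''|+|\varphi_2''|\le C\kappa$. Define
$$Z(x,t)=z(x)+t\eps\Big(\varphi_1(x_i/\eps)\,\widetilde{\lambda\bt}(x)+\varphi_2(x_i/\eps)\,\widetilde{\lambda\bn}(x)\Big),\qquad z'=Z(\cdot,1).$$
By \eqref{moll}, for $|v|=1$ and up to errors of size $\kappa^C\eps\lambda$,
$$D_xZ\,v=\Pi v+v_i\big((b+t\lambda\varphi_1')\bt+t\lambda\varphi_2'\bn\big),\qquad \eps^{-1}\partial_tZ=\lambda(\varphi_1\bt+\varphi_2\bn).$$
The determinant of these main terms is
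$$\frac\lambda b\det(Dz,\bn)\big((b+t\lambda\varphi_1')\varphi_2-t\lambda\varphi_2'\varphi_1\big)\ge\frac\lambda b\det(Dz,\bn)\Big(\frac{3b}4-\frac b4\Big)\ge\frac{\lambda^n}{2\kappa^d}.$$
At $t=1$ the main term of $|Dz'v|^2$ is
$$|\Pi v|^2+v_i^2\big((b+\lambda\varphi_1')^2+(\lambda\varphi_2')^2\big).$$
The factor multiplying $v_i^2$ lies between $\lambda^2$ and $5\lambda^2$, because $b+\lambda\varphi_1'\ge\lambda$ on $I$ and $|\varphi_2'|=1$ elsewhere. So this main term lies between $\frac12(|Dz\,v|^2+\lambda^2v_i^2)$ and $6\lambda^2|v|^2$.

Take $\eps$ to be a sufficiently large negative power of $\kappa$, with exponent depending only on $d$. The errors are then negligible, so $Z$ is a sweep with $|Z-z|\le\lambda/2$ and \eqref{onestep} holds. Since $\|D^2z'\|\le\kappa^C\lambda/\eps$, we have $z'\in\cS(6\kappa,\kappa^{-C})$.

Now perform this step for $i=1,\dots,d$ in turn, rescaling $x$ each time. By \eqref{onestep}, the final immersion satisfies $2^{-d}\lambda|v|\le|Dz'v|\le3^d\lambda|v|$. This proves the lemma.
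\end{proof}

The next lemma makes the hypersurface flare out, in the direction $e$, away from a family of separated balls. Write $t_+=\max(t,1)$.

\begin{lem}\label{flare}
There is $c_0=c_0(d)>0$ such that the following holds for every $z\in\cS(\kappa_0,1)$, with $\lambda=\lambda_z$. There are balls $B_j=B(c_j,r_j)$, $c_0\le r_j\le1/4$, with the balls $B(c_j,r_j+c_0)$ pairwise disjoint, and a smooth map $Y(x,t)$, defined for $0\le t\le1$ if $x\in\bigcup B_j$ and for all $t\ge0$ otherwise, such that $Y(\cdot,0)=z$ and:
\begin{enumerate}
\item[a)] the matrix $\lambda^{-1}(t_+^{-1}D_xY,\ \partial_tY)$ stays in a compact subset of $GL_n^+$ depending only on $d$;
\item[b)] $\|D_x^2Y\|\le Ct_+\lambda$, $\|D_x\partial_tY\|\le C\lambda$ and $|\partial_t^2Y|\le C\lambda/t_+$;
\item[c)] $Y\cdot e\ge c\,t_+\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
We shall choose three constants $\theta$, $R$, $\eps$, in this order, depending only on $d$. The frame $A=(Dz,\lambda\bn)$ satisfies $\det A>0$, $\|A\|=\lambda$, $\|A^{-1}\|\le\kappa_0/\lambda$ and $\|DA\|\le C\lambda$. Mollify at scale $\eps$ and put $\hat A=\widetilde A/\widetilde\lambda$. For $\eps\le c$, \eqref{moll} shows that $\hat A$, $\hat A^{-1}$, $D\hat A$ and $\eps D^2\hat A$ are bounded by $C$.

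With $U,W$ from Lemma \ref{model}, put $V(\xi,t)=(U(\xi,t),t)\in\R^n$. For $t\le2$ we extend it to all $\xi$ by $V=(0,t)$. The matrices
$$J(\xi,t)=\begin{pmatrix}t_+^{-1}(I+D_\xi U)&\partial_tU\\0&1\end{pmatrix}$$
stay in a compact subset of $GL_n^+$, since $U=tW$ for large $t$ and $\det DW>0$.

\textit{Step 1: the balls.} For $\xi\in\Omega$ let $\omega(\xi)$ be the unit vector in the direction of $\hat A(\eps\xi)(W(\xi),1)$. The vector $(W,1)$ and the columns of $(DW,0)$ are linearly independent. Thus, for $\eps\le c$, we have $|D\omega\,v|\ge c|v|$ and $\|D^2\omega\|\le C$. Hence there are $c_1,r_0>0$, depending only on $d$, such that
\begin{equation}\label{inj}
|\omega(\xi)-\omega(\xi')|\ge c_1|\xi-\xi'|\qquad\text{if }\dist(\xi,\Z^d)\ge1/8,\ |\xi-\xi'|\le r_0 .
\end{equation}
An $r_0$-separated set has at most $N=N(d)$ points in each ball of radius $1$. Take $\sigma$ from Lemma \ref{cover} for this $N$, and put $\theta=c_1\sigma/2$. Let $P$ be a maximal $r_0$-separated subset of
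$$\Sigma=\{\xi:\dist(\xi,\Z^d)\ge1/8,\ |\omega(\xi)+e|\le\theta\}.$$
By \eqref{inj}, every point of $\Sigma$ is within $\sigma$ of $P$. Let $B_j$ be the balls of Lemma \ref{cover} dilated by the factor $\eps$ about the origin, and put $c_0=\eps\sigma$. Then
\begin{equation}\label{outside}
\dist(x/\eps,\Z^d)\ge1/8\quad\text{and}\quad|\omega(x/\eps)+e|>\theta\qquad\text{for }x\notin\textstyle\bigcup B_j .
\end{equation}

\textit{Step 2: the map.} Let $\Theta_t$, $0\le t\le1$, be a smooth isotopy of the unit sphere, starting at the identity, such that $\Theta_1$ maps $\{|\omega+e|\ge\theta\}$ into $\{\omega\cdot e\ge1/2\}$. Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$S(p)=|p|\,\Theta_{\chi_0(|p|/R)}(p/|p|).$$
This is an orientation-preserving diffeomorphism of $\R^n$ which equals the identity on $B(0,R)$. It satisfies $\|(DS)^{\pm1}\|\le C$ and $\|D^2S(p)\|\le C/\max(|p|,R)$, with $C$ independent of $R\ge1$. Define
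$$Y(x,t)=z(x)+\eps\widetilde\lambda(x)\,S(p(x,t)),\qquad p(x,t)=\hat A(x)V(x/\eps,t).$$
By \eqref{outside}, $Y$ is smooth on the stated domain. Note that $ct\le|p|\le Ct$.

\textit{Step 3: the estimates.} Differentiating and using \eqref{moll}, we get
$$\big(t_+^{-1}D_xY,\ \eps^{-1}\partial_tY\big)=DS(p)\,A\,J+\big(t_+^{-1}(I-DS(p))Dz,\ 0\big)+O(\eps\lambda),$$
where the implied constant is independent of $R$ and $\eps$. The first term, divided by $\lambda$, stays in a compact subset of $GL^+_n$ independent of $R$ and $\eps$. The second vanishes unless $|p|\ge R$, so it is $O(\lambda/R)$. Thus a) holds if $R$ is large and $\eps$ is small. Fix $R$.

Choose $t_1\ge t_0$, independent of $\eps$, so that $|p|\ge2R$ for $t\ge t_1$. For such $t$ we have $p/|p|=\omega(x/\eps)$. By \eqref{outside}, $S(p)\cdot e\ge|p|/2$, and so $Y\cdot e\ge c\eps t\lambda$. For $t\le t_1$ we have $|Y-z|\le C\eps t_1\lambda\le\lambda/2$ if $\eps$ is small, and then $Y\cdot e\ge\lambda/2$. Fixing $\eps$ gives c).

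Now that $\eps$ is fixed, we have
$$\|D_xp\|+\|D_x^2p\|\le Ct_+,\qquad|\partial_tp|+\|D_x\partial_tp\|\le C,$$
and $|\partial_t^2p|+\|D^2S(p)\|\le C/t_+$. The chain rule gives b).
\end{proof}

Combining the two lemmas gives the basic step of the construction.

\begin{prop}\label{round}
There is $C_0=C_0(d)$ with the following property. Let $0<\tau\le c_0/4$ and $\Lambda\ge1/\tau$, and put $m=\log\Lambda$ and $\ell=\tau m^{-C_0}$. Let $z\in\cS(\kappa_0,1)$ and let $B_j$ be the balls of Lemma \ref{flare}. For any choice of points $p_j\in\frac12B_j$ there is an $H$-sweep, $H=H(d,\tau,\Lambda)$, from $z$ to some $z'\in\cS(\kappa_0,\ell)$ such that
$$\lambda_{z'}\ge\ell\lambda_z\ \text{ on }\R^d,\qquad\lambda_{z'}\ge\ell\Lambda\lambda_z\ \text{ outside }\textstyle\bigcup_jB(p_j,\tau).$$
\end{prop}

\begin{proof}
Write $\lambda=\lambda_z$ and $B_j'=B(c_j,r_j+c_0/2)$. Note that $m\ge\log(1/\tau)\ge2$. All cutoff functions below are smooth, take values in $[0,1]$, and have first and second derivatives bounded by $C$.

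Let $\chi$ equal $0$ on $\bigcup B_j$ and $1$ outside $\bigcup B_j'$. Put $T=\Lambda^\chi$ and $z_1(x)=Y(x,T(x))$. Since $|\nabla T|\le CmT$ and $\|D^2T\|\le Cm^2T$, Lemma \ref{flare} gives
\begin{equation}\label{z1}
cT\lambda|v|\le|Dz_1v|\le CmT\lambda|v|,\qquad\|D^2z_1\|\le Cm^2T\lambda,\qquad z_1\cdot e\ge cT\lambda .
\end{equation}

Next we shrink each $B'_j$ and move it to $p_j$. Let $\chi_j$ be nonincreasing, equal to $1$ on $[0,r_j+c_0/2]$ and to $0$ on $[r_j+3c_0/4,\infty)$. Put
$$\Phi'_t(x)=c_j+\tau^{t\chi_j(|x-c_j|)}(x-c_j)\qquad\text{on }B(c_j,r_j+c_0),$$
and $\Phi_t'(x)=x$ elsewhere. These maps are diffeomorphisms. On $B(c_j,r_j+c_0)$, the singular values of $D\Phi_1'$ lie between $\tau^{\chi_j}$ and $Cm\tau^{\chi_j}$, and $\|D^2\Phi_1'\|\le Cm^2\tau^{\chi_j}$. Let $\Phi_t''$ be the flow of $\sum_j\chi_j^*(x)(p_j-c_j)$, where $\chi_j^*$ is supported in $B_j$ and equals $1$ on $\frac34B_j$. Then $\Phi''_1\circ\Phi'_1$ maps $B_j'$ into $B(p_j,\tau)$.

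Put $\Psi_t=(\Phi_t''\circ\Phi_t')^{-1}$. This isotopy moves points by at most $1$, so $\lambda\circ\Psi_t$ is comparable to $\lambda$. There is a function $q$ with $1\le q\le1/\tau$ such that
\begin{equation}\label{psi}
c\,m^{-1}q|v|\le|D\Psi_1v|\le Cq|v|,\qquad\|D^2\Psi_1\|\le Cm^2q^2 .
\end{equation}
By Lemma \ref{flare}, the map
$$Z(x,t)=Y\big(\Psi_t(x),\,t\,T(\Psi_t(x))\big)$$
is a sweep from $z$ to $z_2=z_1\circ\Psi_1$, with a constant depending only on $d,\tau,\Lambda$. Put $\lambda^*=(T\circ\Psi_1)\lambda$. By \eqref{z1} and \eqref{psi},
$$c\,m^{-1}q\lambda^*|v|\le|Dz_2v|\le Cmq\lambda^*|v|,\qquad\|D^2z_2\|\le Cm^3q^2\lambda^*,\qquad z_2\cdot e\ge c\lambda^* .$$
Therefore $z_2\in\cS(Cm^2,c\tau m^{-4})$ and $\lambda_{z_2}\ge c\lambda^*/m$. Moreover $\lambda^*\ge\lambda$ everywhere, and $\lambda^*=\Lambda\lambda$ outside $\bigcup B(p_j,\tau)$. Rescale, apply Lemma \ref{reset} to $z_2$ with $\kappa=Cm^2$, and concatenate the two sweeps. The proposition follows if $C_0$ is large enough.
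\end{proof}

\section{Proofs of the main results}

\subsection{Mappings with prescribed growth}

\begin{proof}[Proof of Theorem \ref{negative}]
Let $\alpha,\beta$ be as in \eqref{doub}, and put $a=\alpha(1-s)$ and $G=30\beta/a$. We use Proposition \ref{round} with $\Lambda=\tau^{-G}$, where $\tau$ is small, depending on $d,\mu,s$. Then $m=G\log(1/\tau)$, and we may assume $\tau^2\le\ell\le\tau$. By \eqref{thin}, the measure
$$\nu=\sum_i\mu(\Delta_i)^{s-1}\mu|_{\Delta_i}$$
is finite. Put $M_k(x)=\nu(B(x,\ell^k))/\mu(B(x,\ell^k))$. By \eqref{doub}, for small $\tau$,
\begin{equation}\label{Mall}
M_{k+1}\le\ell^{-2\beta}M_k\qquad\text{on }\R^d .
\end{equation}

\textit{Step 1: the induction.} Start with $z_0(x)=(-x_1,x_2,\dots,x_d,1)$, which belongs to $\cS(\kappa_0,1)$. Given $z_k\in\cS(\kappa_0,\ell^k)$, apply Lemma \ref{flare} to $z_k(\ell^k\cdot)$ and scale back. This gives balls $B_j$ with radii between $c_0\ell^k$ and $\ell^k/4$.

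For each $j$, take a maximal disjoint family of balls of radius $2\tau\ell^k$ centred in $\frac12B_j$. They lie in $B_j$ and their doubles cover $\frac12B_j$. So one of them, $B(p_j,2\tau\ell^k)$, satisfies
$$\frac{\nu(B(p_j,2\tau\ell^k))}{\mu(B(p_j,2\tau\ell^k))}\le C\,\frac{\nu(B_j)}{\mu(B_j)},$$
where $C$ depends only on $d$ and $\mu$. If $x\in B(p_j,\tau\ell^k)$, then
$$B(x,\ell^{k+1})\subset B(p_j,2\tau\ell^k)\subset B_j\subset B(x,\ell^k).$$
Since $\tau/\ell=m^{C_0}$, \eqref{doub} gives, for small $\tau$,
\begin{equation}\label{Mbad}
M_{k+1}\le Cm^{C_0\beta}M_k\le\ell^{-a/2}M_k\qquad\text{on }X_k=\textstyle\bigcup_jB(p_j,\tau\ell^k).
\end{equation}
Fix $\tau$ so that all these requirements hold. With these points $p_j$, Proposition \ref{round} provides $z_{k+1}\in\cS(\kappa_0,\ell^{k+1})$ and an $H$-sweep $Z_k$ from $z_k(\ell^k\cdot)$ to $z_{k+1}(\ell^k\cdot)$, where $H$ is independent of $k$. The functions $\rho_k=\ell^k\lambda_{z_k}$ satisfy $\rho_0=1$ and
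\begin{equation}\label{rho}
\rho_{k+1}\ge\ell^2\rho_k\ \text{ on }\R^d,\qquad\rho_{k+1}\ge\ell^2\Lambda\rho_k\ \text{ outside }X_k .
\end{equation}

\textit{Step 2: the mapping.} Put $f(x,y)=(-x_1,x_2,\dots,x_d,y)$ for $y\ge1$, and
$$f(x,y)=Z_k\Big(\frac x{\ell^k},\frac{1-y/\ell^k}{1-\ell}\Big)\qquad\text{for }\ell^{k+1}\le y\le\ell^k,\quad k\ge0 .$$
Then $f$ is locally Lipschitz. By \eqref{sweep}, on the $k$-th slab,
$$\|Df\|\le2H\rho_k\ell^{-k},\qquad-\det Df\ge(\rho_k\ell^{-k})^n/H,\qquad f_n\ge\rho_k/H .$$
After changing the sign of $f_1$, we obtain a quasiregular mapping into $\R^n_+$ with $y\|Df\|\le2H^2f_n$.

This mapping is a local diffeomorphism except on a discrete family of horizontal hyperplanes. Near a point of such a hyperplane, it consists of two orientation-preserving local diffeomorphisms which agree on the hyperplane. They send its two sides to opposite sides of the image hypersurface. So $f$ is locally injective.

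\textit{Step 3: the growth.} Let $J_k(x)$ be the number of $j<k$ with $x\notin X_j$. From \eqref{Mall}, \eqref{Mbad}, \eqref{rho} and $\Lambda\ge\ell^{-G/2}$ we get
\begin{equation}\label{count}
M_k(x)\le M_0(x)\,\ell^{-ak/2-2\beta J_k(x)},\qquad\rho_k(x)\ge\ell^{2k-GJ_k(x)/2}.
\end{equation}
Suppose $x\in\Delta_i$ and $\ell^{k+1}<2r_i\le\ell^k$ with $k\ge0$. Then
$$\nu(B(x,\ell^k))\ge\mu(\Delta_i)^s\ge c\,\mu(B(x,\ell^k))^s,$$
and \eqref{doub} gives $M_k(x)\ge c(x)\ell^{-ak}$, with $c(x)>0$ independent of $i$. If $k$ is large, depending on $x$, the first inequality in \eqref{count} forces $J_k(x)\ge ak/(5\beta)$. The second then gives
$$f_n(x,\ell^k)=z_k(x)\cdot e\ge\rho_k(x)\ge\ell^{-k}.$$
Since $\log f_n$ is Bloch, it follows that $f_n(x,r_i)\ge c/r_i$.
\end{proof}

\subsection{Existence of limits}

In this subsection $f:\R^n_+\to\R^n$ is locally injective and $K$-quasiregular, and constants depend only on $d$ and $K$. We write $d_h$ for the hyperbolic distance. For $w=(x,y)$ put
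$$B_w=B(w,\psi y/10),\qquad\rho(w)=\diam f(B_w).$$
By Theorem \ref{qr}, $f$ is uniformly quasisymmetric on $B(w,\psi y/2)$. So $\rho(w')$ is comparable to $\rho(w)$ for $w'\in B_w$, and a chain of such balls gives
\begin{equation}\label{harnack}
\rho(w')+|f(w')-f(w)|\le Ce^{Cd_h(w,w')}\rho(w),\qquad w,w'\in\R^n_+ .
\end{equation}

A \textit{branch} on a ball $B\subset\R^n$ is a continuous map $g:B\to\R^n_+$ with $f\circ g=\mathrm{id}$. Two branches which agree at a point agree on the intersection of their domains. Let $\delta(w)$ be the supremum of the radii $r$ for which there is a branch on $B(f(w),r)$ sending $f(w)$ to $w$.

\begin{lem}\label{ray}
We have $c\rho\le\delta\le C\rho$. For every $w$ there are a point $a_w$ with $|a_w-f(w)|=\delta(w)$ and a hyperbolic geodesic ray from $w$ along which $\rho\to0$ and $f\to a_w$.
\end{lem}

\begin{proof}
By quasisymmetry, $f(B_w)\supset B(f(w),c\rho(w))$, so $\delta\ge c\rho$. Conversely, let $g$ be a branch on $B(f(w),r)$ with $g(f(w))=w$. It is uniformly quasisymmetric on $B(f(w),r/2)$. Hence the image of $B(f(w),r/4)$ contains a ball centred at $w$ whose radius is comparable to the diameter of that image. This ball lies in $\R^n_+$, so the diameter is at most $Cy$. By quasisymmetry again,
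\begin{equation}\label{koebe}
g\big(B(f(w),cr)\big)\subset B_w .
\end{equation}
Thus $\rho(w)\ge cr$, and $\delta\le C\rho$.

Now let $g$ be the branch on $B=B(f(w),\delta(w))$ with $g(f(w))=w$. By uniqueness of branches, $\delta\circ g$ is $1$-Lipschitz on $B$, so it extends to $\overline B$. Suppose it were bounded below by some $r>0$. The branches on the balls $B(p,r)$, $p\in B$, which extend $g$ would be compatible, because two such balls that meet contain the midpoint of their centres. They would define a branch on a ball larger than $B$, which is impossible. So $\delta\circ g$ vanishes at some $a_w\in\partial B$.

Put $\zeta(t)=g(a_w+e^{-t}(f(w)-a_w))$ for $t\ge0$. Then $\delta(\zeta(t))=e^{-t}\delta(w)$: the upper bound follows from the Lipschitz property, and the lower bound from the existence of $g$ on $B$. Applying \eqref{koebe} at the points $\zeta(t)$, and \eqref{harnack}, we get
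$$c|t-t'|-C\le d_h(\zeta(t),\zeta(t'))\le C|t-t'|+C .$$
So $\zeta$ is a quasigeodesic ray, and it lies at finite Hausdorff distance from a geodesic ray from $w$ \cite[III.H.1.7, III.H.3.1]{BH}. Along $\zeta$ we have $\rho\to0$ and $f\to a_w$. By \eqref{harnack}, the same holds along the geodesic ray.
\end{proof}

\begin{lem}\label{drop}
There is $R=R(d,K)\ge2$ such that for every $w=(x,y)$ there is $w'=(x',y')$ with
$$|x'-x|\le Ry,\qquad y/R\le y'\le y/2,\qquad\rho(w')\le\rho(w)/2 .$$
\end{lem}

\begin{proof}
Otherwise there are counterexamples $f_R$ for $R=2,3,\dots$. Normalize them so that $w=(0,1)$, $f_R(w)=0$ and $\rho(w)=1$. By \eqref{harnack} and uniform local quasisymmetry, a subsequence converges locally uniformly to a locally injective mapping $f$. It is $K$-quasiregular by Theorem \ref{qr} c), and it satisfies $\rho\ge1/2$ on $\{y\le1/2\}$.

For this limit, every ray given by Lemma \ref{ray} must be an upward vertical ray. Any two such rays are asymptotic, so by \eqref{harnack} the point $a_w=a$ does not depend on $w$. Hence
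$$\delta(w)=|f(w)-a|\qquad\text{for all }w\in\R^n_+ .$$
It follows that $f$ omits $a$ and that every ball $B(p,|p-a|/3)$, $p\ne a$, is evenly covered. So $f$ is a covering map onto $\R^n\setminus\{a\}$. Since $n\ge3$, this set is simply connected, and $f$ is a homeomorphism. But $\R^n_+$ is contractible and $\R^n\setminus\{a\}$ is not.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
For a cube $Q$ with centre $x_Q$ and side $l$, put $\rho(Q)=\rho(x_Q,l)$. Iterating Lemma \ref{drop} from $(x_0,y_0)=(x_Q,l/(8R))$, we get points $(x_j,y_j)$ with
$$y_j/R\le y_{j+1}\le y_j/2,\qquad\rho(x_j,y_j)\le C2^{-j}\rho(Q).$$
The $x_j$ converge to a point $x^*$ with $|x^*-x_j|\le2Ry_j$. In particular $|x^*-x_Q|\le l/4$. By \eqref{harnack},
$$\rho(x^*,y)\le C(y/l)^{\log2/\log R}\rho(Q),\qquad0<y\le l .$$
Fix a large integer $L=L(d,K)$, and for each $L$-adic cube $Q$ let $Q^*$ be the child containing $x^*$. This is a selection, and $\rho(Q^*)\le\rho(Q)/2$. Every child $Q'$ satisfies $\rho(Q')\le\Gamma\rho(Q)$, where $\Gamma=\Gamma(d,K)\ge1$.

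Define $\gamma$ by $(2\Gamma)^\gamma=3/2$. By Lemma \ref{select}, the set where $N_k\ge\gamma k$ for infinitely many $k$ is thin, with the stated parameters. For any other $x$ and all large $k$,
$$\rho(Q_k(x))\le2^{-k}(2\Gamma)^{N_k(x)}\rho(Q_0(x))\le(3/4)^k\rho(Q_0(x)).$$
By \eqref{harnack}, $f$ has a finite nontangential limit at $x$.
\end{proof}

\subsection{The characterization}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly b) and c) each imply d), and d) implies a) by Theorem \ref{positive}. Assume a), and let $f$ be given by Theorem \ref{negative}. The map
$$\mathcal L(w)=\Big(\frac{(w_1,\dots,w_d)}{|w|+w_n},\ \log|w|\Big)$$
is an orientation-preserving diffeomorphism of $\R^n_+$ onto the cylinder $\{v\in\R^d:|v|<1\}\times\R$. All singular values of $D\mathcal L(w)$ are comparable to $1/|w|$. So $F=\mathcal L\circ f$ is locally injective and quasiregular, and it is Bloch because $y\|Df\|\le C|f|$. For $x\in E$ we have $F_n(x,r_i)\ge\log(1/r_i)-C$ along a sequence $r_i\to0$. This proves b).

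Now wrap the cylinder around a solid torus by
$$\mathcal W(v,t)=\big(v_1,\dots,v_{d-1},(2+v_d)\cos t,(2+v_d)\sin t\big).$$
The mapping $g=\mathcal W\circ F$ is bounded, locally injective and quasiregular. If $g$ had a limit along a curve, so would $\exp(iF_n)$, and then, by continuity, so would $F_n$. But $F$ is Bloch, so $F_n$ is unbounded along every nontangential curve ending at a point of $E$. This proves c).
\end{proof}

\section{Proofs of Corollaries \ref{small} and \ref{null}}

\begin{proof}[Proof of Corollary \ref{small}]
Take $L=3$ and select the central child of every cube. Let $X$ be the set where $N_k<\gamma k$ for infinitely many $k$. For $0<t\le1$, the number of cubes of side $3^{-k}$ in a unit cube on which $N_k<\gamma k$ is at most $t^{-\gamma k}(1+3^dt)^k$. Choosing first $t$ and then $\gamma$ small makes this at most $3^{\epsilon k/2}$. So $\dim X\le\epsilon$.

Apply Theorem \ref{negative} to the measure and balls of Lemma \ref{select}. Each $x\notin X$ lies in a ball $\Delta_i$ of radius $\sqrt d\,3^{-k}$ for every large $k$. Since $\log f_n$ is Bloch, $f_n(x,y)\ge c/y$ for all small $y$. Thus $F=\mathcal L\circ f$ and $g=\mathcal W\circ F$ satisfy a) and b). For c), let $h$ be $(f+e)/|f+e|^2$ followed by a linear reflection.

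For the last assertion, let $\mu$ be the measure in Theorem \ref{positive}. The exceptional set is $\mu$-null by the Borel--Cantelli lemma. By \eqref{doub} and the mass distribution principle, its complement meets every ball in a set of dimension at least $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{null}]
Starting from $[0,1]^d$, keep only the central triadic child of each cube at step $k$ if $k$ is a perfect square, and keep all the children otherwise. Let $\mathcal C$ be the resulting compact set, and let $\mu$ be doubling. Every triadic cube carries at least a fixed fraction of the mass of its parent, so $\mu(\mathcal C)=0$.

Define a probability measure $\mu'$ on $\mathcal C$ by splitting mass among the children that are kept, in proportion to $\mu$. For a triadic cube $Q$ of side $3^{-k}$ and any $0<s<1$, \eqref{doub} gives
$$\mu'(Q)\le C^{1+\sqrt k}\mu(Q)\le C_s\,\mu(Q)^s .$$
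Hence $\mu'(\Delta)\le C_s'\,\mu(\Delta)^s$ for all balls $\Delta$ of radius at most $1$. If \eqref{thin} holds, the Borel--Cantelli lemma shows that $\mu'$-almost every point lies in only finitely many $\Delta_i$ of radius at most $1$. So $\mathcal C$ is not thin, and the corollary follows from Theorem \ref{positive}.
\end{proof}

\end{document}
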